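\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\id}{\mathrm{id}}

\title[The maximum density of a satisfiable quantum formula]
{The maximum density of a generically satisfiable quantum formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quantum satisfiability, frustration-free Hamiltonian, generic rank,
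extremal hypergraph, quantum Lov\'asz local lemma}

\begin{document}

\begin{abstract}
An instance of quantum $k$-SAT is a list of linear constraints on a tensor
product of $n$ vector spaces, each constraint involving $k$ of the factors.
For generic constraints, the existence of a nonzero solution depends only on
the hypergraph formed by their supports. On qubits, the classical counting
argument shows that a satisfiable hypergraph has at most about $(2^k\log 2)n$
edges.

We determine the optimal bound. A satisfiable $k$-uniform hypergraph on $n$
sites of dimension $d$ has at most $(d^k-1)n/k$ edges, and equality holds
exactly when the sites fall into groups of $k$ that each carry $d^k-1$
constraints. This is a case of the inequality
$\prod_e d_e^{1/(d_e-1)}\le\dim\cH$, which we prove for constraints of
arbitrary sizes and sites of arbitrary dimensions; here $\cH$ is the whole
tensor product and $d_e$ is the dimension of the factor on which the
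constraint $e$ acts. It gives a sharp converse to the quantum Lov\'asz local
lemma that is valid for every hypergraph. For unions of perfect matchings we
also find the largest possible dimension of the generic solution space at
every density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The density problem}
Quantum $k$-SAT, introduced by Bravyi \cite{Bravyi}, asks whether a given
family of $k$-local projectors on $n$ qubits has a common nonzero null vector.
In physical terms, it asks whether a local Hamiltonian is frustration-free.
If the supports of the projectors are fixed and the projectors are otherwise
generic of rank one, then the answer is a property of the hypergraph of
supports \cite{LMSS}. We call the hypergraph \emph{satisfiable} if a null
vector exists and \emph{frustrated} otherwise. Edges may be repeated, since a
projector of rank $r$ amounts to $r$ projectors of rank one with the same
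support.

A first question about this class of hypergraphs is how dense its members can
be. We allow the sites to have any dimension $d\ge2$.

\begin{problem}[Density problem]\label{p density}
Let $M_{k,d}(n)$ be the largest number of edges in a satisfiable $k$-uniform
hypergraph on $n$ sites of dimension $d$. Determine $\sup_n M_{k,d}(n)/n$, and
find the hypergraphs that attain it.
\end{problem}

This is the worst-case counterpart of the threshold problem for random quantum
$k$-SAT \cite{LMSS,BMR,AKS}. We have not seen it posed in exactly this form,
but the work on random formulas contains bounds for it, which we recall for
qubits. Laumann, L\"auchli, Moessner, Scardicchio, and Sondhi \cite{LLMSS}
showed that a hypergraph is satisfiable if its edges have a system of distinct
representatives. Ambainis, Kempe, and Sattath \cite{AKS} proved a quantum
Lov\'asz local lemma, by which a $k$-uniform hypergraph of maximum degree at
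most $2^k/(ek)$ is satisfiable. Sattath, Morampudi, Laumann, and Moessner
\cite{SMLM} extended this to Shearer's criterion.

Proving that a hypergraph is frustrated has been harder. Diagonal projectors
turn the problem into classical $k$-SAT, and a random choice of signs then
shows that a satisfiable hypergraph with $m$ edges has
\begin{equation}\label{e classical}
2^n(1-2^{-k})^m\ge1
\end{equation}
(see \cite{LMSS,BMR}). Thus $m/n$ is at most about $2^k\log 2$. This is the
best bound that we know of in the literature for arbitrary hypergraphs.
Bravyi, Moore, and Russell \cite{BMR} improved it by a constant factor for
random hypergraphs, by cutting them into pieces whose generic solution spaces
can be computed. He, Li, Sun, and Zhang \cite{HLSZ} proved that Shearer's
criterion is necessary as well as sufficient for suitable local dimensions,
which are chosen very large in terms of the hypergraph. For a fixed local
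dimension the criterion is not necessary (Example \ref{ex star}).

In this paper we solve Problem \ref{p density} for all $k$ and $d$. The answer
for qubits is smaller than the bound \eqref{e classical} by a factor of about
$k\log2$.

\subsection{An inequality for satisfiable hypergraphs}
The proof is an induction that shortens edges, so the natural statement allows
edges of different sizes. It costs nothing to let the dimensions vary too.
Give each site $v$ a dimension $d_v\ge2$, and put $d_e=\prod_{v\in e}d_v$ for a
set of sites $e$. A \emph{block} is a hypergraph that consists of a nonempty
set $e$ of sites and $d_e-1$ copies of the edge $e$.

\begin{theorem}[Theorems \ref{t inequality} and \ref{t equality}]
\label{t intro main}
If the hypergraph $G=(V,E)$ is satisfiable, then
\begin{equation}\label{e main}
\sum_{e\in E}\frac{\log d_e}{d_e-1}\ \le\ \sum_{v\in V}\log d_v .
\end{equation}
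Equality holds if and only if $G$ is a disjoint union of blocks.
\end{theorem}

For $n$ qubits, \eqref{e main} reads $\sum_e |e|/(2^{|e|}-1)\le n$. Every
disjoint union of blocks is satisfiable, so we obtain

\begin{corollary}\label{c intro density}
For all $k\ge1$, $d\ge2$, and $n\ge1$,
\[
\Big\lfloor\frac nk\Big\rfloor(d^k-1)\ \le\ M_{k,d}(n)\ \le\ \frac nk\,(d^k-1).
\]
Hence $\sup_n M_{k,d}(n)/n=(d^k-1)/k$, and the hypergraphs that attain this
density are the disjoint unions of blocks on $k$ sites.
\end{corollary}

In particular, a $k$-uniform hypergraph on qubits is frustrated as soon as its
average degree exceeds $2^k-1$. No assumption is made on how its edges overlap.
Other consequences are collected in \S\ref{s consequences}.

Below the critical density one can ask instead for the largest dimension
$D(G)$ of the generic solution space. We answer this for hypergraphs that
decompose into perfect matchings.

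\begin{theorem}[Theorem \ref{t matchings}]\label{t intro matchings}
Let $G$ be a $k$-uniform hypergraph on $n$ sites of dimension $d$ whose edges
can be partitioned into $t\le d^k$ perfect matchings. Then
$D(G)\le(d^k-t)^{n/k}$. Equality holds when the matchings coincide.
\end{theorem}

\subsection{The approach of He, Li, Sun, and Zhang}
Our starting point is a degeneration used in \cite{HLSZ}. The space at one site
is written as a direct sum, and each constraint at that site is made to act on
just one summand. The system then breaks into smaller systems. A generic choice
of the remaining data is optimal for all of these at once, so each may be
degenerated further in its own way.

In \cite{HLSZ} each constraint gets a summand to itself, and the dimensions of
the summands are tuned to exact ratios. This is what requires large sites. A
qubit has only two summands to offer, so the constraints have to share them,
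and they usually cannot be shared evenly. The loss from rounding occurs at
every site, and a sharp result leaves no room for it to accumulate.

We measure an edge by the weight $\log d_e/(d_e-1)$ and always split a site of
least load (Definition \ref{d excess}). The weight plays the role of the
potential $2^{-|e|}$ of Erd\H{o}s and Selfridge \cite{ES}. The main point is
that the term $-1$ in its denominator pays for the rounding exactly. This rests
on an estimate for the greedy partition of a list of numbers, which is proved
in \S\ref{s balancing}.

\subsection{Organization}
Section \ref{s notation} fixes notation and records the basic facts about
generic instances. In \S\ref{s splitting} we describe the splitting of a site,
and in \S\ref{s balancing} we prove the balancing lemma. These are combined in
\S\ref{s proof} to prove Theorem \ref{t intro main}. Section
\ref{s consequences} gives consequences and comparisons. Section
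\ref{s matchings}, which depends only on \S\ref{s notation}, contains the proof
of Theorem \ref{t intro matchings}. Finally, \S\ref{s future} lists what our
methods leave open.

\section{Basic concepts and notation}\label{s notation}

\subsection{Hypergraphs and instances}
Logarithms are natural, $x_+=\max(x,0)$, and $[d]=\{1,\dots,d\}$.

A \emph{hypergraph} $G=(V,E)$ consists of a finite set $V$ of \emph{sites}, an
integer $d_v\ge2$ for each site, and a finite multiset $E$ of subsets of $V$,
called \emph{edges}. Different copies of a subset count as different edges. We
allow $V$ to be empty and we allow empty edges, because both arise in the
induction. Write $E_v$ for the multiset of edges that contain $v$.

For $U\subseteq V$ set
\[
\cH_U=\bigotimes_{v\in U}\CC^{d_v},\qquad d_U=\dim\cH_U ,
\]
so that $\cH_\emptyset=\CC$. We call $d_e$ the \emph{dimension} of the edge
$e$. An \emph{instance} on $G$ is a family $\varphi=(\varphi_e)_{e\in E}$ of
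linear functionals $\varphi_e\in\cH_e^*$. Its \emph{solution space} is
\[
K(\varphi)=\bigcap_{e\in E}
\ker\big(\varphi_e\otimes\id:\cH_V\to\cH_{V\setminus e}\big).
\]
This is the kernel of the Hamiltonian
$\sum_e\varphi_e^\dagger\varphi_e\otimes\id$.

\subsection{Generic instances}
\begin{definition}
Let $D(G)$ be the minimum of $\dim K(\varphi)$ over all instances on $G$. An
instance attaining the minimum is \emph{generic}. The hypergraph $G$ is
\emph{satisfiable} if $D(G)>0$ and \emph{frustrated} if $D(G)=0$.
\end{definition}

The next fact is the geometrization theorem of \cite{LMSS}.

\begin{lemma}\label{l generic}
The generic instances form a nonempty Zariski open subset of
$\bigoplus_{e\in E}\cH_e^*$.
\end{lemma}
\begin{proof}
The space $K(\varphi)$ is the kernel of a matrix whose entries are linear in
$\varphi$. The rank of this matrix is maximal exactly where one of its minors of
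the relevant size is nonzero.
\end{proof}

So every instance on a satisfiable hypergraph has a nonzero solution, and
almost every instance on a frustrated hypergraph has none. A hypergraph with an
empty edge is frustrated, since the corresponding functional can be taken to be
a nonzero scalar.

\begin{example}\label{ex block}
If $E$ consists of $r$ copies of $V$, then $D(G)=(d_V-r)_+$. In particular a
block has $D(G)=1$. The solution space of an instance on a disjoint union is
the tensor product of the solution spaces of the parts. Hence a disjoint union
of blocks is satisfiable, and it gives equality in \eqref{e main}.
\end{example}

\begin{example}\label{ex star}
Let $G$ be a star with $r$ edges of size two, all sites being qubits. Fix any
nonzero vector at the center. Each edge then imposes one linear condition on
its own leaf, so $G$ is satisfiable for every $r$. On the other hand, Shearer's
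criterion for this hypergraph is $r/4<1$. Thus a single site may lie in any
number of edges without causing frustration.
\end{example}

\section{Splitting a site}\label{s splitting}
Here we state the degeneration of \cite{HLSZ} in the form that we need, with
one-dimensional summands that carry several constraints each.

Let $v$ be a site of $G$, put $d=d_v$, and let
$E_v=P_1\sqcup\dots\sqcup P_d$ be a partition into $d$ parts, some of which may
be empty. For $j\in[d]$, the \emph{branch} $G_j$ is the hypergraph on
$V\setminus\{v\}$ with edges
\[
(E\setminus E_v)\ \sqcup\ \{\,e\setminus\{v\}:e\in P_j\,\}.
\]
That is, the edges in $P_j$ are shortened and the other edges at $v$ are
deleted.

\begin{lemma}\label{l splitting}
For every such partition, $D(G)\le D(G_1)+\dots+D(G_d)$. In particular, if $G$
is satisfiable, then so is one of its branches.
\end{lemma}
\begin{proof}
Consider families $\psi=(\psi_e)_{e\in E}$ with
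$\psi_e\in\cH_{e\setminus\{v\}}^*$. Keeping only the members indexed by
$(E\setminus E_v)\sqcup P_j$ gives an instance $\psi^{(j)}$ on $G_j$. The map
$\psi\mapsto\psi^{(j)}$ is linear and surjective. By Lemma \ref{l generic}, the
$\psi$ for which $\psi^{(j)}$ is generic form a nonempty Zariski open set.
Finitely many such sets have a common point, so we can fix $\psi$ with
$\dim K(\psi^{(j)})=D(G_j)$ for all $j$.

Let $\epsilon_1,\dots,\epsilon_d$ be a basis of $\CC^d$, with dual basis
$\epsilon_1^*,\dots,\epsilon_d^*$. Define an instance on $G$ by
\[
\varphi_e=\begin{cases}
\psi_e&\text{if }e\notin E_v,\\
\epsilon_j^*\otimes\psi_e&\text{if }e\in P_j .
\end{cases}
\]
Write $x\in\cH_V$ as $\sum_j\epsilon_j\otimes x_j$ with
$x_j\in\cH_{V\setminus\{v\}}$. For $e\notin E_v$, the constraint $\varphi_e$
annihilates $x$ if and only if $\psi_e$ annihilates every $x_j$. For
$e\in P_j$, it annihilates $x$ if and only if $\psi_e$ annihilates $x_j$.
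Therefore
\[
K(\varphi)=\bigoplus_{j=1}^d\epsilon_j\otimes K(\psi^{(j)}),
\]
and $D(G)\le\dim K(\varphi)=\sum_jD(G_j)$.
\end{proof}

\begin{remark}
Repeated use of the lemma does not produce a diagonal instance. An edge that
survives in two branches may later be assigned to different basis vectors in
the two. These choices need not agree, because each is used only to bound a
generic dimension. A classical formula has no such freedom, as its signs are
fixed once and for all.
\end{remark}

\section{A balancing lemma}\label{s balancing}
We will distribute the edges at a site by the longest-processing-time rule of
Graham \cite{Graham}. The usual estimate for this rule says that the sums of
the parts differ by at most the largest item. We need a bound in terms of a
weighted average of the items.

\begin{lemma}\label{l balancing}
Let $d\ge2$ be an integer, let $I$ be a finite set, and let
$0<\lambda_i\le b_i\le1$ for $i\in I$. Put $\Lambda=\sum_i\lambda_i$. There is a
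partition $I=P_1\sqcup\dots\sqcup P_d$ with the following properties.
\begin{enumerate}
\item[(a)] For every $j\in[d]$,
\begin{equation}\label{e balancing}
d\sum_{i\in P_j}b_i\ \ge\ \sum_{i\in I}(1-\lambda_i)b_i-(d-1-\Lambda)_+ .
\end{equation}
\item[(b)] Suppose that $\Lambda=d-1$ and that $\lambda_i<b_i$ whenever
$b_i<1$. If \eqref{e balancing} is an equality for some $j$, then all the $b_i$
are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $d$ empty parts. Take the items in weakly decreasing order of $b_i$,
and put each one into a part whose current sum is least. Let $h_j$ be the final
sum of $P_j$. Number the parts so that $h_1\le\dots\le h_d$, and set
\[
\omega=\sum_{j=1}^d(h_j-h_1)=\sum_{i\in I}b_i-dh_1 .
\]
Statement (a) is equivalent to
\begin{equation}\label{e waste}
\omega\ \le\ \sum_{i\in I}\lambda_ib_i+(d-1-\Lambda)_+ .
\end{equation}
This is clear if $I$ is empty, so assume that it is not.

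Let $\beta$ be the value of the last item put into $P_d$, and call the items
placed after this one \emph{late}. Late items have $b_i\le\beta$, and all other
items have $b_i\ge\beta$. Just before the last item of $P_d$ was placed, every
part had sum at least $h_d-\beta$. Hence $h_1\ge h_d-\beta$, and
\begin{equation}\label{e late total}
\sum_{i\in P_j,\ i\text{ late}}b_i\ \le\ h_j-h_d+\beta\ \le\ 1
\qquad(j\in[d]).
\end{equation}
Define
\[
R_j=\sum_{i\in P_j,\ i\text{ late}}b_i(\beta-b_i).
\]
We have $R_d=0$. Since $\beta-b_i\le1$, the case $j=1$ of \eqref{e late total}
gives
\begin{equation}\label{e extreme parts}
(h_d-h_1)+R_1\le\beta .
\end{equation}
We claim that also
\begin{equation}\label{e middle parts}
(h_j-h_1)+R_j\le\beta\qquad(1<j<d).
\end{equation}
If $P_j$ has no late item, then $R_j=0$ and $h_j-h_1\le h_d-h_1\le\beta$.
Otherwise let $c$ be the value of the last item of $P_j$. This item is late and
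is the smallest in $P_j$. When it was placed, $P_j$ had the least sum, and the
least sum never decreases. So $h_j-h_1\le c$. By \eqref{e late total} we have
$R_j\le\beta-c$, and \eqref{e middle parts} follows.

Adding \eqref{e extreme parts} to the $d-2$ inequalities \eqref{e middle parts}
yields
\begin{equation}\label{e waste upper}
\omega\ \le\ (d-1)\beta-\sum_{i\text{ late}}b_i(\beta-b_i).
\end{equation}
On the other hand,
\begin{equation}\label{e average lower}
\sum_{i\in I}\lambda_ib_i
\ \ge\ \beta\Lambda-\sum_{i\text{ late}}\lambda_i(\beta-b_i)
\ \ge\ \beta\Lambda-\sum_{i\text{ late}}b_i(\beta-b_i).
\end{equation}
The first inequality holds because $b_i\ge\beta$ for items that are not late,
and the second because $\lambda_i\le b_i$. Since $0<\beta\le1$, we also have
$(d-1-\Lambda)_+\ge\beta(d-1-\Lambda)$. So the right-hand side of
\eqref{e waste} is at least that of \eqref{e waste upper}. This proves (a).

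For (b), equality in \eqref{e balancing} for some $j$ forces equality in
\eqref{e waste}, and hence in both steps of \eqref{e average lower}. As the
$\lambda_i$ are positive, the first step shows that $b_i=\beta$ for every item
that is not late. A late item with $b_i<\beta$ would have $b_i<1$, so
$\lambda_i<b_i$, and the second step would be strict. Thus $b_i=\beta$ for all
$i$.
\end{proof}

\section{The inequality and its extremal hypergraphs}\label{s proof}
In this section we prove Theorem \ref{t intro main}. We first show that a site
can be split with a controlled effect on the difference between the two sides
of \eqref{e main}.

\subsection{Weights, loads, and excess}
For $x\ge1$ define
\[
w(x)=\int_0^1\frac{ds}{1+s(x-1)} .
\]
Then $w(1)=1$ and $w(x)=\log x/(x-1)$ for $x>1$. The integral shows that $w$ is
strictly decreasing and that
\begin{equation}\label{e w bounds}
\frac1x<w(x)<1\qquad(x>1).
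\end{equation}

\begin{definition}\label{d excess}
The \emph{load} of a site $v$ and the \emph{excess} of $G$ are
\[
L_v=\sum_{e\in E_v}\frac1{d_e-1},\qquad
\ex(G)=\sum_{e\in E}w(d_e)-\sum_{v\in V}\log d_v .
\]
\end{definition}

If $G$ has no empty edge, then $\log d_e=\sum_{v\in e}\log d_v$ gives
\begin{equation}\label{e excess loads}
\ex(G)=\sum_{v\in V}(L_v-1)\log d_v .
\end{equation}

\begin{proposition}\label{p step}
Let $v$ be a site of $G$, and put $d=d_v$ and $L=L_v$. There is a partition
$E_v=P_1\sqcup\dots\sqcup P_d$ whose branches all satisfy
\begin{equation}\label{e step}
\ex(G_j)\ \ge\
\begin{cases}
\ex(G)+(1-L)\big(\log d-1+\frac1d\big)&\text{if }L\le1,\\[1mm]
\ex(G)-(L-1)\log d&\text{if }L>1 .
\end{cases}
\end{equation}
Moreover, if $L=1$ and $\ex(G_j)=\ex(G)$ for some $j$, then the edges in $E_v$
all have the same dimension $N$, and $|P_j|=N/d-1$.
\end{proposition}

Note that $\log d-1+\frac1d>0$ by \eqref{e w bounds}.

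\begin{proof}
For $e\in E_v$ set
\[
x_e=\frac{d_e}{d},\qquad b_e=w(x_e),\qquad\lambda_e=\frac{d-1}{d_e-1}.
\]
Thus $b_e$ is the weight of the shortened edge $e\setminus\{v\}$, and
$\Lambda=\sum_e\lambda_e=(d-1)L$. If $x_e=1$, then $\lambda_e=b_e=1$. If
$x_e>1$, then \eqref{e w bounds} gives
\[
0<\lambda_e=\frac{d-1}{dx_e-1}<\frac1{x_e}<b_e<1 .
\]
So Lemma \ref{l balancing} applies with $I=E_v$, and we take the partition that
it provides.

We have $1-\lambda_e=d(x_e-1)/(d_e-1)$ and $(x_e-1)b_e=\log x_e$. Therefore
\[
w(d_e)=\frac{\log d+\log x_e}{d_e-1}
=\frac{\log d}{d_e-1}+\frac{(1-\lambda_e)b_e}{d}.
\]
In passing from $G$ to $G_j$, we remove the site $v$ and the edges of $E_v$,
and we add the shortened edges of $P_j$. Hence
\begin{align}
\ex(G_j)-\ex(G)
&=\log d-\sum_{e\in E_v}w(d_e)+\sum_{e\in P_j}b_e\notag\\
&=(1-L)\log d+\sum_{e\in P_j}b_e
  -\frac1d\sum_{e\in E_v}(1-\lambda_e)b_e .\label{e difference}
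\end{align}
By Lemma \ref{l balancing} (a), this is at least
$(1-L)\log d-\frac{d-1}{d}(1-L)_+$, which is \eqref{e step}.

Now suppose that $L=1$ and $\ex(G_j)=\ex(G)$. By \eqref{e difference}, equality
holds in \eqref{e balancing}. Lemma \ref{l balancing} (b) shows that the $b_e$
are all equal. Since $w$ is injective, the $d_e$ have a common value $N$, and
$L=1$ means that $|E_v|=N-1$. Dividing the equality in \eqref{e balancing} by
the common value of the $b_e$ gives $d\,|P_j|=|E_v|-\Lambda=N-d$.
\end{proof}

\begin{example}
Take all sites to be qubits, and measure weights in units of $\log2$. Edges of
sizes $1,2,3$ then have weights $1,\frac23,\frac37$.

Suppose that $v$ lies in one edge of size two and four of size three. Its load
is $\frac{19}{21}$, and these edges have total weight $\frac{50}{21}$. Removing
$v$ frees one unit, so the excess does not drop if each branch receives weight
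at least $\frac{29}{21}$. The shortened edges have weights
$1,\frac23,\frac23,\frac23,\frac23$, and the greedy rule divides them into
parts of weights $\frac53$ and $2$.

Suppose instead that $v$ lies in seven edges of size three. Its load is $1$, and
each branch needs weight $7\cdot\frac37-1=2$. The smaller part has three edges,
of total weight exactly $2$.
\end{example}

\subsection{The inequality}
\begin{theorem}\label{t inequality}
If $\ex(G)>0$, then $G$ is frustrated.
\end{theorem}
\begin{proof}
We use induction on $|V|$. A hypergraph with an empty edge is frustrated, so
assume that $G$ has none. Since $\ex(G)>0$, there is at least one edge, and
hence at least one site.

If $V=\{v\}$, then \eqref{e excess loads} gives $L_v>1$, that is, $|E|\ge d_v$.
So $G$ is frustrated by Example \ref{ex block}.

Now let $|V|\ge2$. Choose a site $v$ of least load and split it as in
Proposition \ref{p step}. If $L_v\le1$, then every branch has
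$\ex(G_j)\ge\ex(G)>0$. If $L_v>1$, then all sites have load greater than $1$,
and \eqref{e step} and \eqref{e excess loads} give
\[
\ex(G_j)\ \ge\ \sum_{u\ne v}(L_u-1)\log d_u\ >\ 0 .
\]
In both cases every branch is frustrated by induction. By Lemma
\ref{l splitting}, so is $G$.
\end{proof}

A satisfiable hypergraph has no empty edge, so for such a hypergraph the
conclusion $\ex(G)\le0$ is the inequality \eqref{e main}.

\subsection{The case of equality}
\begin{theorem}\label{t equality}
A satisfiable hypergraph has excess zero if and only if it is a disjoint union
of blocks.
\end{theorem}
\begin{proof}
One direction is Example \ref{ex block}. For the other, let $G$ be satisfiable
with $\ex(G)=0$. We use induction on $|V|$. If $V$ is empty, then $G$ has no
edges and is the empty union.

Let $v$ be any site with $L_v\le1$, and split it as in Proposition
\ref{p step}. By Lemma \ref{l splitting}, some branch $G_j$ is satisfiable.
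Theorem \ref{t inequality} gives $\ex(G_j)\le0$. Comparing with \eqref{e step},
we find that $L_v=1$ and $\ex(G_j)=0$. So no site has load less than $1$, and by
\eqref{e excess loads} every site has load exactly $1$. The argument just given
therefore applies at every site, and the last part of Proposition \ref{p step}
shows that
\begin{equation}\label{e homogeneous}
\parbox{0.8\textwidth}{for each site $u$, the edges in $E_u$ have a common
dimension $N_u$, and $|E_u|=N_u-1$.}
\end{equation}

Fix a site $v$ and a satisfiable branch $G_j$ at $v$, and put $d=d_v$ and
$N=N_v$. By induction, $G_j$ is a disjoint union of blocks.

If $N=d$, then $E_v$ consists of $d-1$ copies of $\{v\}$ and $P_j$ is empty. So
$G$ is the disjoint union of $G_j$ and a block on $\{v\}$.

If $N>d$, then $|P_j|=N/d-1\ge1$. Choose $e\in P_j$. The set $e\setminus\{v\}$
is an edge of $G_j$, so it is the set of sites of one of the blocks of $G_j$.
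Hence every edge of $G_j$ that meets it has dimension $N/d$. Let
$u\in e\setminus\{v\}$. Then $N_u=d_e=N$. An edge of $G$ containing $u$ but not
$v$ would be an edge of $G_j$ of dimension $N$ that meets $e\setminus\{v\}$,
which is impossible. Thus $E_u\subseteq E_v$, and by \eqref{e homogeneous} these
multisets have the same size. So $E_u=E_v$ for all $u\in e$.

It follows that every edge in $E_v$ contains $e$. Having the same dimension as
$e$, it equals $e$ as a set. It also follows that no other edge of $G$ meets
$e$. So $e$ carries a block of $G$, and the rest of $G$ is $G_j$ with its block
on $e\setminus\{v\}$ removed.
\end{proof}

This completes the proof of Theorem \ref{t intro main}. For Corollary
\ref{c intro density}, put $d_v=d$ and $d_e=d^k$ in \eqref{e main} to get the
upper bound and the extremal hypergraphs. The lower bound comes from
$\lfloor n/k\rfloor$ disjoint blocks together with isolated sites.

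\section{Consequences and comparisons with other bounds}\label{s consequences}

\subsection{A converse to the local lemma}
The next statement is immediate from \eqref{e excess loads} and Theorem
\ref{t intro main}.

\begin{corollary}\label{c converse}
Suppose that $\sum_{e\ni v}1/(d_e-1)\ge1$ for every site $v$. Then $G$ is
either frustrated or a disjoint union of blocks.
\end{corollary}

Consider $k$-uniform hypergraphs on qubits in which every site has degree
$\Delta$. By \cite{AKS}, all of them are satisfiable if $\Delta\le2^k/(ek)$. By
Corollary \ref{c converse}, all of them are frustrated if $\Delta\ge2^k$, and
blocks show that $2^k$ cannot be lowered.

\subsection{Systems of representatives}
By \cite{LLMSS}, a hypergraph on qubits is satisfiable if each edge can be
assigned to one of its sites with no site used twice. There is a necessary
condition of the same kind.

\begin{corollary}
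Let $G$ be a satisfiable $k$-uniform hypergraph on sites of dimension $d$. Then
each edge can be assigned to one of its sites so that no site is used more than
$\lceil(d^k-1)/k\rceil$ times. This number is best possible.
\end{corollary}
\begin{proof}
Let $E'$ be a submultiset of $E$, and let $U$ be the union of its members.
Deleting edges and then isolated sites preserves satisfiability, so $(U,E')$ is
satisfiable. Hence $|E'|\le|U|(d^k-1)/k$. Now apply Hall's marriage theorem with
$\lceil(d^k-1)/k\rceil$ copies of each site. A block shows that fewer copies do
not suffice.
\end{proof}

\subsection{Comparisons}
For qubits, the following table compares the density allowed by
\eqref{e classical} with the true maximum.
\[
\begin{array}{c|ccccc}
k&2&3&4&5&6\\ \hline
\text{bound from \eqref{e classical}}&2.41&5.19&10.74&21.83&44.01\\
(2^k-1)/k&1.5&2.33&3.75&6.2&10.5
\end{array}
\]
The upper bounds proved in \cite{BMR} for the threshold density of random
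quantum $k$-SAT are $3.594$ for $k=3$ and about $0.573\cdot2^k$ for large $k$.
Corollary \ref{c intro density} gives smaller values, although it makes no use
of randomness. It also has no classical analog: random classical $k$-SAT
formulas are satisfiable with high probability up to density
$2^k\log2-O(k)$ \cite{AP}, whereas generic quantum constraints on the same
hypergraphs have no solution above density $(2^k-1)/k$. We do not claim that
our bound is sharp for random hypergraphs, which are far from being unions of
blocks.

\section{The solution space of a union of perfect matchings}\label{s matchings}
A \emph{perfect matching} of $V$ is a partition of $V$ into nonempty edges. We
show that adding a perfect matching with $N$ edges lowers $D(G)^{1/N}$ by at
least one. The proof uses the standard fact that the leading exponents of a
space of polynomials at a general point form an order ideal, as in the theory of
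generic initial ideals \cite{Galligo}. We include the short argument.

\begin{proposition}\label{p matching}
Let $\{e_1,\dots,e_N\}$ be a perfect matching of $V$, with $N\ge1$, and let $Y$
be a subspace of $\cH_V$. There are functionals $\varphi_i\in\cH_{e_i}^*$ such
that $Y'=Y\cap\bigcap_i\ker(\varphi_i\otimes\id)$ satisfies
\[
(\dim Y')^{1/N}\le\big((\dim Y)^{1/N}-1\big)_+ .
\]
\end{proposition}
\begin{proof}
Identify $\cH_{e_i}$ with the polynomials in $z_i$ of degree less than
$d_{e_i}$. Then $Y$ is a space of polynomials in $z=(z_1,\dots,z_N)$. For
$a\in\ZZ_{\ge0}^N$, let $\rho_a\in Y^*\otimes\CC(z)$ be the map
$f\mapsto\partial^af$. Only finitely many $\rho_a$ are nonzero. They span
$Y^*\otimes\CC(z)$ over $\CC(z)$, because their values at $z=0$ span $Y^*$.

Order the exponents lexicographically. Let $F$ be the set of $a$ such that
$\rho_a$ is not a $\CC(z)$-linear combination of the $\rho_{a'}$ with $a'<a$.
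Then $|F|=\dim Y$. For each $a\notin F$ fix a relation
\begin{equation}\label{e relation}
\rho_a=\sum_{a'<a}c_{a,a'}(z)\,\rho_{a'},
\end{equation}
taking all coefficients to be zero if $\rho_a=0$. Let $\delta_i$ be the $i$-th
unit vector. Differentiating \eqref{e relation} with respect to $z_i$ expresses
$\rho_{a+\delta_i}$ in terms of the $\rho_{a'}$ and $\rho_{a'+\delta_i}$ with
$a'<a$, and all these exponents precede $a+\delta_i$. So $a+\delta_i\notin F$.
Thus $F$ is closed under decreasing coordinates within $\ZZ_{\ge0}^N$.

Choose a point $p\in\CC^N$ at which the finitely many nonzero $c_{a,a'}$ are
regular, and let $\varphi_i$ be evaluation at $z_i=p_i$. Then $Y'$ consists of
the $f\in Y$ that are divisible by $\prod_i(z_i-p_i)$. We may assume that
$Y'\ne0$. The \emph{leading exponent} of a nonzero $f\in Y$ is the least $a$
with $\partial^af(p)\ne0$. By \eqref{e relation}, it lies in $F$.

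Let $A$ be the set of leading exponents of the nonzero elements of $Y'$. By
Gaussian elimination $|A|=\dim Y'$, and every $a\in A$ has all its coordinates
positive. Hence $A-\{0,1\}^N\subseteq F$, and so
\[
\big(A+[0,1]^N\big)+[-1,0]^N\ \subseteq\ F+[0,1]^N .
\]
The two summands on the left have volumes $|A|$ and $1$, and the set on the
right has volume $|F|$. The Brunn--Minkowski inequality now gives
$|A|^{1/N}+1\le|F|^{1/N}$.
\end{proof}

\begin{theorem}\label{t matchings}
Let $G$ be a $k$-uniform hypergraph on $n\ge1$ sites of dimension $d$ whose
edges can be partitioned into $t\le d^k$ perfect matchings. Then
$D(G)\le(d^k-t)^{n/k}$. Equality holds when the matchings coincide.
\end{theorem}
\begin{proof}
Put $N=n/k$ and start with $Y=\cH_V$, for which $(\dim Y)^{1/N}=d^k$. Apply
Proposition \ref{p matching} to each matching in turn. This produces an instance
$\varphi$ on $G$ with $(\dim K(\varphi))^{1/N}\le d^k-t$. The last statement
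follows from Example \ref{ex block}.
\end{proof}

\begin{example}
Place $n$ sites on a circle, where $k$ divides $n$, and put $r$ edges on each
arc of $k$ consecutive sites. These edges form $kr$ perfect matchings. So a
Hamiltonian with an independent generic projector of rank $r\le d^k/k$ on each
arc has a kernel of dimension at most $(d^k-kr)^{n/k}$.
\end{example}

\section{Future work}\label{s future}
We expect Corollary \ref{c intro density} and Theorem \ref{t matchings} to be
special cases of one inequality, which we have not been able to prove.

\begin{conjecture}
If $G$ is a satisfiable $k$-uniform hypergraph with $m$ edges on $n\ge1$ sites
of dimension $d$, then
\[
D(G)^{k/n}+\frac{km}{n}\ \le\ d^k .
\]
\end{conjecture}

Replacing $D(G)$ by $1$ gives the upper bound of Corollary
\ref{c intro density}, and Theorem \ref{t matchings} proves the conjecture for
unions of perfect matchings.

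Two other questions remain. When $k$ does not divide $n$, Corollary
\ref{c intro density} determines $M_{k,d}(n)$ only up to an additive error
smaller than $d^k$. Also, our extremal hypergraphs rely on repeated edges. It
would be interesting to know the largest density of a satisfiable hypergraph in
which any two edges share at most one site. For qubits, the local lemma and
Corollary \ref{c intro density} place it between a constant multiple of
$2^k/k^2$ and $(2^k-1)/k$.

\end{document}
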